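\documentclass[a4paper, 11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calr}{\mathcal{R}}
\newcommand{\cale}{\mathcal{E}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\ve}{\varepsilon}
\newcommand{\act}{\curvearrowright}
\newcommand{\sh}{\mathrm{H}}

\begin{document}

\title[Orbit equivalence preserves entropy]{Orbit equivalence preserves entropy for non-amenable groups with infinite amenable radical}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Rokhlin entropy is an orbit equivalence invariant of all free, ergodic, probability-measure-preserving actions of any non-amenable group with an infinite amenable normal subgroup, and in particular of any non-amenable group with infinite FC-center. Nothing is assumed about the orbit equivalence or the second group. The same holds for torsion-free, non-amenable, inner amenable groups and for products such as $F_2\times F_2$. For these groups, this establishes the invariance conjectured by Bowen and Tucker-Drob.
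\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

Let $G$ be a countable group and $G\act (X,\mu)$ an ergodic action preserving a standard probability measure (a \textit{p.m.p.}\ action). A countable Borel partition of $X$ is \textit{generating} if its translates generate the Borel sigma field modulo null sets. The \textit{Rokhlin entropy} $h(G\act X)$ is the infimum of the Shannon entropies $\sh(\alpha)$ of the generating partitions $\alpha$ (\cite{sew}). It extends Kolmogorov-Sinai entropy, and for a Bernoulli shift of an infinite sofic group it equals the entropy of the base (see \cite{bow} and the introduction of \cite{btd}).

In general, orbit equivalence does not preserve entropy. All free ergodic p.m.p.\ actions of infinite amenable groups are orbit equivalent (\cite{ow}), and so are all non-trivial Bernoulli shifts of the free group $F_2$ (\cite{bow-oe}). On the other hand, Bernoulli shifts are cocycle superrigid for infinite groups with property (T), for products of a non-amenable group with an infinite group (\cite{popa-t}, \cite{popa-gap}), and for non-amenable inner amenable groups (\cite{td}). Bowen and Tucker-Drob \cite{btd} conjectured that when the Bernoulli extensions of $G$ are cocycle superrigid with countable targets, the entropy of \textit{every} free ergodic p.m.p.\ action of $G$ is an orbit equivalence invariant. They proved this for weak Pinsker entropy, which measures only the Bernoulli direct factors of an action, and left it open for Rokhlin and sofic entropy.

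Other invariance theorems put a condition on the orbit equivalence. Entropy relative to a factor is preserved if the cocycle is measurable with respect to that factor (\cite{rw}, \cite{sew}). Austin \cite{aus} proved invariance under integrable orbit equivalence for finitely generated amenable groups. Kerr and Li \cite{kl} proved invariance of maximum sofic entropy under orbit equivalences whose cocycle partitions have finite Shannon entropy, for sofic groups with a w-normal amenable subgroup that is neither locally finite nor virtually cyclic.

We impose no such condition. Following Popa \cite{popa-coh}, call an infinite subgroup $N$ of $G$ \textit{wq-normal} if $G$ is the only subgroup $L\supset N$ that contains every $g\in G$ for which $L\cap gLg^{-1}$ is infinite. Infinite normal subgroups are wq-normal. Our hypothesis on $G$ is the following:
\begin{enumerate}
\item[$(\star)$] The group $G$ has an infinite, amenable, wq-normal subgroup whose normalizer is non-amenable.
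\end{enumerate}

\begin{thm}\label{thm-main}
Let $G$ be a countable group satisfying $(\star)$ and $H$ an arbitrary countable group. Let $G\act (X,\mu)$ and $H\act (Y,\eta)$ be free ergodic p.m.p.\ actions. If they are orbit equivalent, then $h(G\act X)=h(H\act Y)$. More generally, if their orbit equivalence relations have isomorphic restrictions to sets $D\subset X$ and $D'\subset Y$ of positive measure, then
\[\frac{h(G\act X)}{\mu(D)}=\frac{h(H\act Y)}{\eta(D')}.\]
\end{thm}

To our knowledge, this is new already for $F_2\times \Z$ and $F_2\times F_2$.

\begin{cor}\label{cor-groups}
Theorem \ref{thm-main} applies to the following countable groups:
\begin{enumerate}
\item[(i)] non-amenable groups with an infinite amenable normal subgroup, including all non-amenable groups with infinite FC-center or AC-center;
\item[(ii)] torsion-free, non-amenable, inner amenable groups;
\item[(iii)] products $\Lambda \times \Delta$, where $\Lambda$ is non-amenable and $\Delta$ has an infinite amenable subgroup.
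\end{enumerate}
\end{cor}

Class (i) contains every non-amenable inner amenable group which is linear or has property (T) (\cite{td}, \cite{ktd}). Kida and Tucker-Drob \cite{ktd} proved that groups with infinite AC-center have the Schmidt property, so they have actions whose full groups contain non-trivial central sequences. Some of them, like $F_2\times \Z$, have actions whose orbit equivalence relation is isomorphic to all of its amplifications. Theorem \ref{thm-main} shows that this flexibility cannot be used to change entropy.

\begin{cor}\label{cor-fund}
Let $G\act (X,\mu)$ be a free ergodic p.m.p.\ action.
\begin{enumerate}
\item[(i)] If $G$ satisfies $(\star)$ and $0<h(G\act X)<\infty$, then the orbit equivalence relation has trivial fundamental group.
\item[(ii)] Let $G$ be a product of two non-elementary hyperbolic groups. If $L^\infty(X)\rtimes G\simeq L^\infty(Y)\rtimes H$ for a free ergodic p.m.p.\ action $H\act Y$, then $h(G\act X)=h(H\act Y)$.
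\end{enumerate}
\end{cor}

\medskip

\noindent \textbf{A summary of the proof.}
Austin, and Kerr and Li, record the cocycle along a sparse connected subgraph of a Cayley graph. This takes little entropy provided that the values of the cocycle on each generator have finite entropy. We follow the same plan. For an arbitrary cocycle, however, the description of an edge can be arbitrarily long, and the subgraph has to avoid the expensive edges wherever they lie.

We therefore assign an arbitrary finite weight to each pair of points in an orbit. We call an equivalence relation \textit{sparsely generated} if, whatever the weights are, its restriction to some non-null set is generated by a graph of arbitrarily small total weight (Subsection \ref{subsec-er}). This strengthens cost $1$ and does not refer to a group. Theorem \ref{thm-ent} shows that all free actions generating such an ergodic relation have the same entropy. The main work lies in the next theorem.

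\begin{thm}\label{thm-sparse}
If a countable group $G$ satisfies $(\star)$, then the orbit equivalence relation of every free p.m.p.\ action of $G$ is sparsely generated.
\end{thm}

Let $N$ be the subgroup in $(\star)$. The key step is to join the points of a small set into infinite classes inside the $N$-orbits, using little weight. We do this by moving a pair of points of one $N$-orbit along two parallel paths of light edges, labelled by elements of the normalizer of $N$. If the conjugation action on $N$ has large F\o lner sets, as in the inner amenable case, then many pairs can be moved to a common position and share a single expensive edge. Otherwise, a spectral gap shows that short paths of light edges already reach very many points of the $N$-orbit. Once infinite classes are available, amenability and wq-normality of $N$ complete the graph at negligible expense.

We also obtain an approximate form of cocycle superrigidity, which holds for all free ergodic actions.

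\begin{thm}\label{thm-cocycle}
Let $G$ satisfy $(\star)$, let $G\act (X,\mu)$ be a free ergodic p.m.p.\ action, and let $\ve>0$. Every Borel cocycle of this action into a countable group is cohomologous to a cocycle measurable with respect to the factor generated by a partition of Shannon entropy less than $\ve$.
\end{thm}

\begin{rem}
The conjecture of Bowen and Tucker-Drob is not settled here in full. We do not treat sofic entropy, and we do not reach all groups with property (T) or all inner amenable groups with torsion. Our proof does not use superrigidity of Bernoulli shifts.
\end{rem}

\noindent \textbf{An organization of the paper.}
Section \ref{sec-sparse} introduces sparse generation and deduces Theorems \ref{thm-main} and \ref{thm-cocycle} from Theorem \ref{thm-sparse}. Section \ref{sec-red} reduces Theorem \ref{thm-sparse} to Proposition \ref{prop-merge} and proves the corollaries. That proposition is proved in Sections \ref{sec-folner} and \ref{sec-gap}, which treat the two cases described above. Null sets are ignored throughout.

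\section{Sparsely generated equivalence relations}\label{sec-sparse}

\subsection{Equivalence relations and weights}\label{subsec-er}

Let $\calr$ be a measure-preserving countable Borel equivalence relation on a standard finite measure space $(X,\mu)$. It carries the measure
\[\nu(\Theta)=\int_X |\{\, y\mid (y,x)\in \Theta\,\}|\,d\mu(x).\]
We write $\calr|_A$ for the restriction of $\calr$ to $A\subset X$, and $\langle \Theta\rangle$ for the equivalence relation generated by $\Theta\subset \calr$. A \textit{complete section} is a Borel set meeting almost every class. We call $\calr$ \textit{aperiodic} if almost every class is infinite.

A \textit{weight} is a Borel function $w\colon \calr\to [1,\infty)$, and we set $|\Theta|_w=\int_\Theta w\,d\nu$. We say that $\calr$ is \textit{sparsely generated} if for every weight $w$ and every $\ve>0$, there are Borel sets $\Theta\subset \calr$ and $A\subset X$ such that
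\[|\Theta|_w<\ve,\qquad \mu(A)>0,\qquad \calr|_A\subset \langle \Theta\rangle.\]

The following standard facts will be used freely (see \cite{km} and \cite{kst}).
\begin{enumerate}
\item[(a)] Suppose that the domain $V$ of a Borel map $\psi$ splits into countably many sets on each of which $\psi$ is injective and measure-preserving. Then $\int_{\psi(V)}u\leq \int_V u\circ \psi$ for every Borel $u\geq 0$. This applies to the maps below which move points within their classes. For instance, if a path of total weight at most $\ell$ is attached in a Borel way to each point of $V$, then the edges of all these paths form a set of weight at most $\ell$ times the measure of $V$.
\item[(b)] A locally finite Borel graph has a maximal independent set which is Borel. If its degrees are bounded, then it has a proper Borel coloring with finitely many colors.
\item[(c)] The relation $\calr$ is aperiodic if and only if it has complete sections of arbitrarily small measure. Every restriction of an aperiodic relation is aperiodic.
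\end{enumerate}

\begin{lem}\label{lem-marker}
If $\calr$ is aperiodic, $u\colon X\to [0,\infty)$ is Borel and $\ve>0$, then $\calr$ has a complete section $B$ with $\int_B u\,d\mu<\ve$.
\end{lem}

\begin{proof}
For each $k\geq 1$, take a complete section of the restriction of $\calr$ to $\{u\leq k\}$ of measure less than $\ve 2^{-k}/k$. Let $B$ be their union.
\end{proof}

\begin{lem}\label{lem-restrict}
If $\calr$ is ergodic and sparsely generated and $\mu(D)>0$, then $\calr|_D$ is sparsely generated.
\end{lem}

\begin{proof}
Choose a Borel map $r\colon X\to D$ with $(r(x),x)\in \calr$. Given a weight $w$ on $\calr|_D$, take $\Theta$ and $A$ for the weight $w\circ (r\times r)$ on $\calr$. By (a), the sets $(r\times r)(\Theta)$ and $r(A)$ work for $w$.
\end{proof}

\subsection{Coding of cocycles}

For a partition $\alpha$ of a $G$-space, let $\sigma_G(\alpha)$ be the invariant sigma field that it generates. We set $\sh_2(t)=-t\log t-(1-t)\log (1-t)$ and note that $\sh_2(t)\leq 2\sqrt{t}$.

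\begin{prop}\label{prop-code}
Let $G\act (X,\mu)$ be a free p.m.p.\ action of an infinite group, with orbit equivalence relation $\calr$. Suppose that $\calr|_D$ is sparsely generated, and let $c\colon \calr|_D\to C$ be a Borel cocycle into a countable group. Then for every $\ve>0$, there are a countable partition $P$ of $X$ with $\sh(P)<\ve$ and a set $A\subset D$ with $0<\mu(A)<\ve$ such that $\sigma_G(P)$ contains $A$ and all the sets
\[A(g,k)=\{\, x\in A\mid gx\in A,\ c(gx,x)=k\,\}\qquad (g\in G,\ k\in C).\]
\end{prop}

\begin{proof}
Enumerate $G\times C$ as $(g_i,k_i)$, $i\geq 1$. Give the pair $(y,x)\in \calr|_D$ the label $i$ and the weight $i^2$ if $y=g_ix$ and $c(y,x)=k_i$. For a small $\ve'>0$, take $\Theta$ and $A$ with $|\Theta|_w<\ve'$ and $\calr|_A\subset \langle \Theta\rangle$. Shrink $A$ so that $0<\mu(A)<\ve'$.

Let $B_i$ be the set of $x$ for which $(g_ix,x)$ lies in $\Theta$ and has label $i$. Then $\sum_i i^2\mu(B_i)<\ve'$. The partition $P$ generated by $A$ and the sets $B_i$ is countable by the Borel-Cantelli lemma. By the Cauchy-Schwarz inequality,
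\[\sh(P)\leq 2\sqrt{\ve'}+2\sum_i \sqrt{\mu(B_i)}\leq 5\sqrt{\ve'}.\]

From a point $x$, an edge of $\Theta$ with label $i$ can be followed forward exactly when $x\in B_i$, and backward exactly when $x\in g_iB_i$. Thus, given a finite sequence of labels and directions, the set of points from which it can be followed belongs to $\sigma_G(P)$. If $(g,k)$ is the corresponding product of the elements $(g_i,k_i)^{\pm 1}$, then the path from $x$ ends at $gx$ and $c(gx,x)=k$. Since $\calr|_A\subset \langle \Theta\rangle$ and the action is free, $A(g,k)$ is the intersection of $A\cap g^{-1}A$ with the union of these sets over all sequences with product $(g,k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-cocycle}]
We regard the given cocycle $c$ as a map on $\calr$. By Theorem \ref{thm-sparse}, Proposition \ref{prop-code} applies with $D=X$. Fix an enumeration of $G$, let $t(x)$ be its first element with $t(x)x\in A$, and set $r(x)=t(x)x$. The cocycle $c'(g,x)=c(r(gx),r(x))$ is cohomologous to $c$. The map $t$ is $\sigma_G(P)$-measurable. On the set where $t(x)=s$ and $t(gx)=s'$, we have $c'(g,x)=k$ if and only if $sx\in A(s'gs^{-1},k)$. Hence $c'$ is $\sigma_G(P)$-measurable.
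\end{proof}

\subsection{Invariance of entropy}

Theorem \ref{thm-main} follows from Theorem \ref{thm-sparse}, Lemma \ref{lem-restrict} and the following:

\begin{thm}\label{thm-ent}
For $j=1,2$, let $G_j\act (X_j,\mu_j)$ be a free ergodic p.m.p.\ action of an infinite group. Suppose that the restrictions of the two orbit equivalence relations to non-null sets $D_j\subset X_j$ are isomorphic and sparsely generated. Then
\[h(G_1\act X_1)/\mu_1(D_1)=h(G_2\act X_2)/\mu_2(D_2).\]
\end{thm}

\begin{proof}
Identify $D_1$ and $D_2$ with one set $D$, on which $\mu_2=t\mu_1$ for $t=\mu_2(D_2)/\mu_1(D_1)$. By symmetry, it is enough to prove $h(G_2\act X_2)\leq t\,\sh(\alpha)$ for each generating partition $\alpha$ of $X_1$ with finite entropy.

Apply Proposition \ref{prop-code} to the action of $G_2$, a small $\ve>0$, and the $G_1$-valued cocycle given by $c(y,x)x=y$. We obtain a partition $P$ of $X_2$ and a set $A\subset D$ such that $\sigma_{G_2}(P)$ contains $A$ and the sets
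\[A(h,g)=\{\, x\in A\mid hx=gx\in A\,\}\qquad (h\in G_2,\ g\in G_1).\]
Put $a=\mu_1(A)<\ve/t$.

Enumerate $G_1=\{g_1=e,g_2,\ldots\}$. Write each point of $X_1$ as $g_ix$ with $x\in A$ and $i$ minimal, and let $I(x)$ be the set of indices $i$ that occur with a given $x\in A$. Then $\int_A|I(x)|\,d\mu_1=1$, so $I(x)$ is finite. For $x\in A$, let $\beta(x)$ be the word obtained by listing the cells $\alpha(g_ix)$, $i\in I(x)$, in increasing order of $i$. Set $\beta=*$ on $X_2\setminus A$, and regard $\beta$ as a countable partition of $X_2$.

To estimate $\sh(\beta)$, define a probability vector $q$ by $q(*)=1-ta$ and
\[q(Q_1\cdots Q_n)=ta\cdot a(1-a)^{n-1}\mu_1(Q_1)\cdots \mu_1(Q_n)\qquad (n\geq 1,\ Q_i\in \alpha).\]
The points $g_ix$ with $x\in A$ and $i\in I(x)$ cover $X_1$ exactly once. Gibbs' inequality therefore gives
\[\sh(\beta)\leq -\int_{X_2}\log q(\beta)\,d\mu_2=\sh_2(ta)+t\,\sh_2(a)+t\,\sh(\alpha).\]

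It remains to show that $\calf=\sigma_{G_2}(P\vee \beta)$ is the whole Borel sigma field, since we may then let $\ve\to 0$. For $g\in G_1$, the set $\{x\in A\mid gx\in A\}=\bigcup_hA(h,g)$ lies in $\calf$. We have $i\in I(x)$ if and only if $g_j^{-1}g_ix\notin A$ for all $j<i$, so $I$ is $\calf$-measurable. Using $\beta$, we see that $\calf$ contains
\[A_{i,Q}=\{\, x\in A\mid i\in I(x),\ g_ix\in Q\,\}\]
for all $i$ and $Q\in \alpha$. Hence, for every $g\in G_1$, it contains
\[A\cap g^{-1}Q=\bigcup_i\bigcup_{h\in G_2}A(h,g_i^{-1}g)\cap h^{-1}A_{i,Q}.\]
As $\alpha$ is generating, $\calf$ contains all Borel subsets of $A$. The $G_2$-translates of $A$ cover $X_2$, so $\calf$ contains all Borel subsets of $X_2$.
\end{proof}

\section{Groups with an amenable wq-normal subgroup}\label{sec-red}

From now on, $G\act (X,\mu)$ is a free p.m.p.\ action, $\calr$ is its orbit equivalence relation, and $w$ is a weight on $\calr$. For a subgroup $L$ of $G$, we denote the orbit equivalence relation of $L$ by $\calr_L$.

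\subsection{Reduction to merging within orbits of a subgroup}

The next proposition is the heart of the paper. It does not require $N$ to be amenable.

\begin{prop}\label{prop-merge}
Let $N$ be an infinite subgroup of $G$ with non-amenable normalizer. Then there are Borel sets $X'\subset X$ of measure arbitrarily close to $1$, each with a constant $C$, having the following property. For every Borel $A\subset X'$, there are Borel sets $A'\subset A$ and $\Theta\subset \calr$ such that
\begin{enumerate}
\item[(1)] $\mu(A')\leq \frac{7}{8}\mu(A)$ and $|\Theta|_w\leq C\mu(A)^{1/2}$, and
\item[(2)] almost every $x\in A$ is $\langle \Theta\rangle$-equivalent to a point of $A'\cap Nx$.
\end{enumerate}
\end{prop}

We deduce Theorem \ref{thm-sparse} from it after two lemmas. The first is a counterpart of the Burton-Keane uniqueness theorem \cite{bk}. The second adapts a familiar argument from the theory of cost (\cite{gab}, \cite{td}).

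\begin{lem}\label{lem-amen}
Let $N$ be an amenable subgroup of $G$, let $A\subset X$ be Borel, and let $\cale$ be an aperiodic subrelation of $\calr_N|_A$. For every $\ve>0$, there is $\Theta\subset \calr$ with $|\Theta|_w<\ve$ and $\calr_N|_A\subset \langle \cale\cup \Theta\rangle$.
\end{lem}

\begin{proof}
The set $\calr_N|_A$ is a countable union of Borel sets on each of which $w$ is bounded. It is therefore enough to show that for each Borel $\Psi\subset \calr_N|_A$, there is $\Theta\subset \Psi$ with $\nu(\Theta)$ arbitrarily small and $\Psi\subset \langle \cale\cup \Theta\rangle$.

By \cite{ow}, $\calr_N|_A$ is an increasing union of relations $\cale_k$ with finite classes. For each $\cale_k$-class, form the multigraph whose vertices are the $(\cale\cap \cale_k)$-classes in it and whose edges are the elements of $\Psi$ in it. Choose spanning forests of these multigraphs in a Borel way, and let $\Theta_k\subset \Psi$ be the set of their edges. Then $\Psi\cap \cale_k\subset \langle \cale\cup \Theta_k\rangle$. A forest has fewer edges than vertices, so
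\[\nu(\Theta_k)\leq \int_A|[x]_{\cale\cap \cale_k}|^{-1}\,d\mu(x).\]
This tends to $0$ because $\cale$ is aperiodic. Let $\Theta$ be the union of the $\Theta_k$ along a sufficiently fast subsequence.
\end{proof}

\begin{lem}\label{lem-wq}
Let $N$ be an infinite wq-normal subgroup of $G$ and $A$ a complete section of $\calr_N$. For every $\ve>0$, there is $\Theta\subset \calr$ with $|\Theta|_w<\ve$ and $\calr|_A\subset \langle \calr_N|_A\cup \Theta\rangle$.
\end{lem}

\begin{proof}
Choose a Borel map $r\colon X\to A$ with $r(x)\in Nx$ which is the identity on $A$. Let $L$ be the set of $g\in G$ for which there are sets $\Theta$ of arbitrarily small weight with
\[(r(gx),r(x))\in \langle \calr_N|_A\cup \Theta\rangle\quad \text{for almost every } x.\]
Then $L$ is a subgroup containing $N$. Since $L$ is countable, a single $\Theta$ of arbitrarily small weight serves all of its elements. It thus suffices to prove $L=G$.

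Suppose that $L'=L\cap g^{-1}Lg$ is infinite. By Lemma \ref{lem-marker}, $\calr_{L'}$ has a complete section $B$ for which $\Theta'=\{(r(gx),r(x))\mid x\in B\}$ has arbitrarily small weight. Let $\Theta$ serve all elements of $L$. Given $x$, choose $l\in L'$ with $lx\in B$. Consecutive terms of
\[r(x),\quad r(lx),\quad r(glx)=r((glg^{-1})gx),\quad r(gx)\]
are equivalent in $\langle \calr_N|_A\cup \Theta\cup \Theta'\rangle$. Hence $g\in L$, and wq-normality gives $L=G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sparse}]
Let $N$ be as in $(\star)$, and take $X'$ and $C$ from Proposition \ref{prop-merge}. Let $A_0$ be a complete section of $\calr_N|_{X'}$ of small measure. Repeated application of the proposition gives sets $A_0\supset A_1\supset \cdots$ with $\mu(A_j)\leq (7/8)^j\mu(A_0)$, and sets $\Theta_j$ of total weight at most $16C\mu(A_0)^{1/2}$. Every $A_j$ is a complete section of $\langle \bigcup_i\Theta_i\rangle\cap \calr_N|_{A_0}$, so this relation on $A_0$ is aperiodic.

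Carry this out for a sequence of sets $X'$ whose measures tend to $1$, and take unions. Given $\ve>0$, we obtain a complete section $A$ of $\calr_N$ and a set $\Theta$ with $|\Theta|_w<\ve$ such that $\langle \Theta\rangle\cap \calr_N|_A$ is aperiodic on $A$. By Lemmas \ref{lem-amen} and \ref{lem-wq}, we can enlarge $\Theta$ to a set of weight less than $3\ve$ with $\calr|_A\subset \langle \Theta\rangle$.
\end{proof}

\subsection{An outline of Sections \ref{sec-folner} and \ref{sec-gap}}\label{subsec-outline}

We fix notation for the proof of Proposition \ref{prop-merge}. Enlarging $w$ only makes the statement stronger. We may therefore assume that $w$ is symmetric, and that for all $x$ and $t$ only finitely many $y$ satisfy $w(y,x)\leq t$.

Fix a finitely generated non-amenable subgroup $\Lambda$ of the normalizer of $N$. It acts on $N$ by conjugation. Let $F$ be the union of the finite orbits of this action. We distinguish two cases according to the following condition:
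\begin{enumerate}
\item[(A)] There are finite sets $\Phi_i\subset N$ with $|\Phi_i|\to \infty$ and $|s\Phi_is^{-1}\bigtriangleup \Phi_i|/|\Phi_i|\to 0$ for every $s\in \Lambda$.
\end{enumerate}
Section \ref{sec-folner} treats the case where (A) holds, and Section \ref{sec-gap} the case where it fails. In the latter case $F$ is finite, and the representation of $\Lambda$ on $\ell^2(N\setminus F)$ has no almost invariant vectors. Indeed such vectors would yield F\o lner sets in $N\setminus F$, whose sizes would tend to infinity because all orbits there are infinite.

Set $\rho=10^{-3}$. Taking a high convolution power of a lazy symmetric random walk, choose a finitely supported symmetric probability measure $\sigma$ on $\Lambda$ whose averaging operator has norm at most $\rho$ on $\ell^2(\Lambda)$ and, if (A) fails, also on $\ell^2(N\setminus F)$. In particular,
\begin{equation}\label{eq-kesten}
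\sigma^{*k}(g)\leq \rho^k\quad \text{for all } g\in \Lambda \text{ and } k\geq 0.
\end{equation}
Fix a small $\delta>0$, and choose $K$ with
\begin{equation}\label{eq-K}
\int_X\sigma(\{\, s\mid w(sx,x)>K\,\})\,d\mu(x)\leq \delta.
\end{equation}
Call $(s,x)\in \Lambda\times X$ \textit{light} if $w(sx,x)\leq K$.

Both cases use the following pruning lemma, which is in the spirit of the threshold results for invariant percolation in \cite{blps}.

\begin{lem}\label{lem-core}
Let $\Lambda$ act on a standard $\sigma$-finite measure space $(Z,\zeta)$, preserving $\zeta$. Let $O\subset \Lambda\times Z$ be a Borel set such that $(s,z)\in O$ implies $(s^{-1},sz)\in O$. For $U\subset Z$, put
\[\deg_U(z)=\sigma(\{\, s\mid (s,z)\in O,\ sz\in U\,\}),\qquad p(U)=\int_U(1-\deg_U)\,d\zeta.\]
Then every Borel set $U$ of finite measure has a Borel subset $W$ with $\zeta(U\setminus W)\leq 3p(U)$ and $\deg_W\geq 1/3$ on $W$.
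\end{lem}

\begin{proof}
Set $U_0=U$, $B_k=\{z\in U_k\mid \deg_{U_k}(z)<1/3\}$ and $U_{k+1}=U_k\setminus B_k$. By symmetry, $\int_{U_{k+1}}\deg_{B_k}=\int_{B_k}\deg_{U_{k+1}}$. Hence
\[p(U_{k+1})=p(U_k)-\int_{B_k}(1-\deg_{U_k})+\int_{B_k}\deg_{U_{k+1}}\leq p(U_k)-\frac{\zeta(B_k)}{3}.\]
Thus $\sum_k\zeta(B_k)\leq 3p(U)$. The set $W=\bigcap_kU_k$ satisfies the degree bound because $\sigma$ is finitely supported.
\end{proof}

\subsection{Examples and consequences}

\begin{proof}[Proof of Corollary \ref{cor-groups}]
The groups in (i) plainly satisfy $(\star)$. The AC-center is an amenable normal subgroup containing the FC-center (\cite[Lemma 3.1]{ktd}), so groups with infinite FC-center or AC-center are included.

For (ii), we use an argument from \cite{td}. Let $m$ be a conjugation-invariant mean on $G$ vanishing on finite sets. Recall that a group is amenable if it preserves a mean on a set in which all stabilizers are amenable. Thus for every non-amenable subgroup $L$, the intersection of $L$ with the centralizer $C_G(g)$ is non-amenable for $m$-almost every $g$. In particular some $h\neq e$ has non-amenable centralizer. Put $N=\langle h\rangle\simeq \Z$.

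Let $L\supset N$ be a subgroup containing every $g$ with $L\cap gLg^{-1}$ infinite. Then $L$ contains $C_G(h)$, so it is non-amenable. Since $L\cap C_G(g)\subset L\cap gLg^{-1}$, we get $m(L)=1$. For every $g\in G$, the set $L\cap gLg^{-1}$ then has mean $1$ and is infinite. Hence $L=G$, and $N$ is wq-normal.

For (iii), let $N$ be an infinite amenable subgroup of $\Delta$. It is centralized by $\Lambda$. A subgroup $L$ as above therefore contains $\Lambda$, and equals $G$ because $\Lambda$ is infinite and normal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-fund}]
The fundamental group consists of the ratios $\mu(D)/\mu(D')$ with $\calr|_D\simeq \calr|_{D'}$, so (i) follows from Theorem \ref{thm-main}. In (ii), $L^\infty(X)$ is the only Cartan subalgebra of $L^\infty(X)\rtimes G$ up to unitary conjugacy (\cite[Theorem 1.1]{pv}). By Singer's theorem \cite{singer}, the two actions are orbit equivalent, and Corollary \ref{cor-groups} (iii) applies.
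\end{proof}

\section{The case where condition (A) holds}\label{sec-folner}

In this section we prove Proposition \ref{prop-merge} under condition (A).

\subsection{Ladders}

The group $\Lambda$ acts on $(\calr_N,\nu)$ by $s(y,x)=(sy,sx)$, freely and preserving the measure. This action sends $(nx,x)$ to $((sns^{-1})sx,sx)$. We call an element $(y,x)$ of $\calr_N$ a \textit{rung} at $x$. Let $O$ be the set of pairs $(s,(y,x))$ such that both $(s,x)$ and $(s,y)$ are light.

The set $U^i=\{(nx,x)\mid x\in X,\ n\in \Phi_i\}$ has measure $|\Phi_i|$. By (A) and (\ref{eq-K}), we have $p(U^i)\leq 3\delta|\Phi_i|$ for large $i$. Let $W^i\subset U^i$ be given by Lemma \ref{lem-core}, and let $f_i(x)$ be the number of rungs of $W^i$ at $x$, divided by $|\Phi_i|$. Then $0\leq f_i\leq 1$ and $\int f_i\,d\mu\geq 1-9\delta$. Passing to a subsequence, assume that $f_i$ converges weak$^*$ to $f\in L^\infty(X)$. We set
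\[X'=\{\, x\mid f(x)\geq 3/4\,\},\]
so that $\mu(X')\geq 1-36\delta$.

Let $A\subset X'$ have measure $a>0$, and put $M=100/a$. Choose $i$ so large that $\int_Af_i\,d\mu\geq 2a/3$ and $|\Phi_i|\geq M$. Write $\Phi=\Phi_i$ and $W=W^i$. The set $A_1=\{x\in A\mid f_i(x)\geq 1/3\}$ has measure at least $a/2$.

Join $z\in W$ to $sz$ whenever $\sigma(s)>0$, $(s,z)\in O$ and $sz\in W$. We call a path in this graph a \textit{ladder}. Its two coordinates trace two paths in $X$, its \textit{rails}, all of whose edges have weight at most $K$. The use of ladders rests on the following observation:
\begin{enumerate}
\item[(L)] If $\Theta$ contains the rails of a ladder, and one end of the ladder belongs to $\langle \Theta\rangle$, then so does the other end.
\end{enumerate}

Since $\deg_W\geq 1/3$, a $\sigma$-random word of length $k$ traces a ladder from a given $z\in W$ with probability at least $3^{-k}$. By (\ref{eq-kesten}), the ball of radius $k$ about $z$ thus has at least $(3\rho)^{-k}\geq 2^k$ points. Let $Z_0=W$, and for $k\geq 1$ let $Z_k$ be a maximal Borel subset of $W$ whose points are at mutual distance greater than $2k$. The balls of radius $k$ about the points of $Z_k$ are disjoint, so
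\begin{equation}\label{eq-net}
\nu(Z_k)\leq 2^{-k}|\Phi|.
\end{equation}
By maximality, there are Borel maps $\pi_k\colon Z_k\to Z_{k+1}$ such that $z$ is joined to $\pi_k(z)$ by a ladder of length at most $2k+2$. We choose these ladders in a Borel way. Finally, fix $I$ with
\begin{equation}\label{eq-I}
4K|\Phi|\sum_{k\geq I}(k+1)2^{-k}\leq a.
\end{equation}

\subsection{Selection of rungs}

We have no upper bound on $|\Phi|$ in terms of $a$, so (\ref{eq-net}) is too weak as it stands. The next lemma replaces $|\Phi|$ with $M$. For $Z'\subset Z_I$ and $k\leq I$, let $Z_k'\subset Z_k$ be the inverse image of $Z'$ under $\pi_{I-1}\circ \cdots \circ \pi_k$. Put $C_0=\sum_{k\geq 0}(k+1)2^{-k/4}$.

\begin{lem}\label{lem-thin}
There are Borel sets $Z'\subset Z_I$ and $A_2\subset A_1$ such that $\mu(A_2)\geq a/4$, the set $Z_0'$ has at least $M/6$ rungs at every point of $A_2$, and
\[\sum_{k<I}(k+1)\nu(Z_k')^{1/4}\leq 2C_0M^{1/4}.\]
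\end{lem}

\begin{proof}
Let $\tau=\pi_{I-1}\circ \cdots \circ \pi_0$. Distinct rungs at one point lie in distinct $\Lambda$-orbits, since $\Lambda$ acts freely on $X$. They therefore have distinct images under $\tau$. Join two points of $Z_I$ if they are the images of distinct rungs at one point. This graph has bounded degrees, so it has a proper Borel coloring with finitely many colors. Keep each color independently with probability $M/|\Phi|$, and let $Z'$ be the set of points whose color is kept.

For $x\in A_1$, the number of rungs of $Z_0'$ at $x$ is binomial with mean at least $M/3$. By Chebyshev's inequality, it is less than $M/6$ with probability at most $12/M\leq 0.12$. By Markov's inequality, with probability at least $0.76$ the set $A_2$ of points of $A_1$ with at least $M/6$ such rungs has measure at least $\mu(A_1)/2\geq a/4$.

By (\ref{eq-net}), the expectation of $\nu(Z_k')$ is at most $2^{-k}M$. By concavity, the sum in the lemma has expectation at most $C_0M^{1/4}$. The required bound on it thus holds with probability at least $1/2$, and some choice of colors has both properties.
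\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-merge} under condition (A)]
For $x\in A_2$, put $\Pi(x)=\{y\mid (y,x)\in Z_0'\}$. Let $A_3$ be a maximal Borel subset of $A_2$ for which the sets $\Pi(x)$ are mutually disjoint. Then $\mu(A_3)\leq 6/M=0.06a$. The set $A'=(A\setminus A_2)\cup A_3$ has measure at most $7a/8$.

For each $x\in A_2\setminus A_3$, choose in a Borel way $x'\in A_3$ and $y\in \Pi(x)\cap \Pi(x')$. Let $V_0\subset Z_0'$ be the set of all the resulting rungs $(y,x)$ and $(y,x')$. Then $\nu(V_0)\leq 2a$. Since $x'\in Nx$, it remains to find a set $\Theta$ of weight at most $Ca^{1/2}$ with $V_0\subset \langle \Theta\rangle$.

Put $V_{k+1}=\pi_k(V_k)$. Let $\Theta_1$ consist of the rails of the ladders from $z$ to $\pi_k(z)$, for all $k\geq 0$ and $z\in V_k$. By fact (a),
\[|\Theta_1|_w\leq 4K\sum_{k\geq 0}(k+1)\nu(V_k).\]
The terms with $k\geq I$ contribute at most $a$, by (\ref{eq-net}) and (\ref{eq-I}). For $k<I$, we have
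\[\nu(V_k)\leq \min\{2a,\nu(Z_k')\}\leq (2a)^{3/4}\nu(Z_k')^{1/4}.\]
As $(2a)^{3/4}M^{1/4}\leq 6a^{1/2}$, Lemma \ref{lem-thin} gives $|\Theta_1|_w\leq 48KC_0a^{1/2}+a$.

Declare two elements of $V_0$ equivalent if they have the same image in some $V_k$. This is a measure-preserving relation on a space of finite measure. It is aperiodic: a Borel transversal of its finite classes injects into every $V_k$, and $\nu(V_k)\to 0$. By Lemma \ref{lem-marker}, it has a complete section $\Theta_2\subset V_0$ with $|\Theta_2|_w<a$.

Every rung in $V_0$ is joined to a rung in $\Theta_2$ by a ladder whose rails lie in $\Theta_1$. By (L), we have $V_0\subset \langle \Theta_1\cup \Theta_2\rangle$. The proposition follows with $C=48KC_0+2$.
\end{proof}

\section{The other case}\label{sec-gap}

Suppose now that (A) fails. Let $d(x,y)$ be the least total weight of a path in $\calr$ from $x$ to $y$. By our assumptions on $w$, the balls of the metric $d$ on each orbit are finite. We show that they contain many points of the $N$-orbit of their center.

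\begin{prop}\label{prop-growth}
There are a Borel set $X'$ with $\mu(X')\geq 1-5\delta$ and a number $\ell_*$ such that
\[|\{\, y\in Nx\mid d(x,y)\leq \ell\,\}|\geq \ell^2\quad \text{for all } x\in X' \text{ and } \ell\geq \ell_*.\]
\end{prop}

This will follow from Lemma \ref{lem-square} below. Apply Lemma \ref{lem-core} with $Z=U=X$ and with $O$ the set of light pairs. We obtain a set $X_0$ with $\mu(X_0)\geq 1-3\delta$ and $\deg_{X_0}\geq 1/3$ on $X_0$. For $x\in X_0$, put
\[S_\ell(x)=\{\, y\in Nx\cap X_0\mid d(x,y)\leq \ell\,\},\]
and let $Y(\ell,m)$ be the set of $x\in X_0$ with $|S_\ell(x)|\geq m$.

\begin{lem}\label{lem-square}
Let $r$ be a positive even integer and $\ell>0$. Put $m=12^r$ and $\ell'=4\ell+2Kr$. Then
\[\mu(Y(\ell,m)\setminus Y(\ell',m^2))\leq (|F|+4)2^{-r}.\]
\end{lem}

\begin{proof}
Choose a maximal Borel set $Y'\subset Y(\ell,m)$ for which the sets $S_\ell(x)$, $x\in Y'$, are disjoint. Assign the points of $S_\ell(x)$ to $x$, and assign each remaining point of $Y(\ell,m)$ to a point of $Y'$ in its $N$-orbit within distance $2\ell$. Subdividing the resulting finite sets, we get a Borel set $D$ with $Y(\ell,m)\subset D\subset X_0$ and a subrelation $\cale$ of $\calr_N|_D$ whose classes have diameter at most $4\ell$ and size in $[m,2m)$.

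For a word $u=(s_1,\ldots,s_r)$ in $\Lambda$, put $\bar{u}=s_r\cdots s_1$ and $u^*=(s_r^{-1},\ldots,s_1^{-1})$. Say that $u$ is \textit{open} at $x$ if the path that it traces from $x$ stays in $X_0$ and all its steps are light. Then $u$ is open at $x$ if and only if $u^*$ is open at $\bar{u}x$. We measure words by $\sigma^{\otimes r}$ and set $\gamma=6^{-r}$. The proof consists of three estimates.

First, let $B_1$ be the set of $x\in D$ such that the words $u$ open at $x$ with $\bar{u}x\in D$ have measure less than $2\gamma$. Define a self-adjoint operator on $L^2(X_0)$ by $T\phi(x)=\sum_s\sigma(s)\phi(sx)$, where the sum runs over the $s$ with $(s,x)$ light and $sx\in X_0$. Then $T1\geq 1/3$, and $T^r1_{B_1}\leq T^r1_D<2\gamma$ on $B_1$. Hence
\[2\gamma\mu(B_1)\geq \Vert T^{r/2}1_{B_1}\Vert_2^2\geq \langle 1_{B_1},T^{r/2}1\rangle^2\geq 3^{-r}\mu(B_1)^2,\]
and so $\mu(B_1)\leq 2\cdot 2^{-r}$.

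Second, suppose that $u$ is open at $x$ and $\bar{u}x\in D$. Call $u$ \textit{shared} at $x$ if $u^*$ is open at more than $|F|$ points of the $\cale$-class of $\bar{u}x$, and \textit{unshared} otherwise. For a fixed $u$, the image under $\bar{u}$ of the set of points at which $u$ is unshared meets each $\cale$-class in at most $|F|$ points. That set therefore has measure at most $|F|/m$. Let $B_2$ be the set of points at which the unshared words have measure greater than $\gamma$. Then
\[\mu(B_2)\leq |F|/(m\gamma)=|F|2^{-r}.\]

Third, let $B_3=D\setminus (B_1\cup B_2\cup Y(\ell',m^2))$. At each point of $B_3$, the shared words have measure at least $\gamma$. Consider the subsets
\begin{align*}
P&=\{\, (x,n)\mid x\in B_3,\ nx\in S_{\ell'}(x)\,\},\\
Q&=\{\, (x,n)\mid x\in D,\ (nx,x)\in \cale\,\}
\end{align*}
of $X\times (N\setminus F)$. They have measure at most $m^2$ and $2m$, respectively. The group $\Lambda$ acts on this space by $s(x,n)=(sx,sns^{-1})$. Let $\Sigma$ be the associated $\sigma$-averaging operator on $L^2$. Then
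\[\Vert \Sigma\phi(\cdot,n)\Vert_2\leq \sum_s\sigma(s)\Vert \phi(\cdot,sns^{-1})\Vert_2,\]
so $\Vert \Sigma\Vert\leq \rho$ by the choice of $\sigma$.

Let $u$ be shared at $x\in B_3$. There are more than $|F|$ points $y'$ in the $\cale$-class of $\bar{u}x$ at which $u^*$ is open. For each of them, $y=\bar{u}^{-1}y'$ lies in $Nx\cap X_0$, and $d(x,y)\leq Kr+4\ell+Kr=\ell'$. At least one such $y$ is of the form $nx$ with $n\notin F$. For this $n$, we have $(x,n)\in P$ and $\bar{u}(x,n)\in Q$. It follows that
\[\gamma\mu(B_3)\leq \langle 1_P,\Sigma^r1_Q\rangle\leq \rho^r(2m^3)^{1/2}.\]
Since $6\cdot 12^{3/2}\rho<1/2$, we get $\mu(B_3)\leq 2\cdot 2^{-r}$.

The set in the lemma is contained in $B_1\cup B_2\cup B_3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-growth}]
Put $r_j=2^jr_0$ and $m_j=12^{r_j}$, where the even integer $r_0$ is so large that $(|F|+4)\sum_j2^{-r_j}\leq \delta$. For almost every $x\in X_0$, the set $Nx\cap X_0$ is infinite. We can thus choose $\ell_0$ with $\mu(X_0\setminus Y(\ell_0,m_0))\leq \delta$.

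Define $\ell_{j+1}=4\ell_j+2Kr_j$ and $X'=\bigcap_jY(\ell_j,m_j)$. Since $m_{j+1}=m_j^2$, Lemma \ref{lem-square} gives $\mu(X')\geq 1-5\delta$. We have $\ell_j\leq 4^j(\ell_0+Kr_0)$, whereas $m_j$ grows doubly exponentially. Hence for all large $j$, all $x\in X'$ and all $\ell\in [\ell_j,\ell_{j+1})$, we have $|S_\ell(x)|\geq m_j\geq \ell_{j+1}^2\geq \ell^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-merge} when condition (A) fails]
Take $X'$ and $\ell_*$ from Proposition \ref{prop-growth}. Let $A\subset X'$ have measure $a>0$, and put $\ell=\ell_*+2a^{-1/2}$. Choose a maximal Borel set $A'\subset A$ for which the sets $\{y\in Nx\mid d(x,y)\leq \ell\}$, $x\in A'$, are disjoint. Then $\mu(A')\leq \ell^{-2}\leq a/4$.

By maximality, each $x\in A$ is joined to a point of $A'\cap Nx$ by a path of weight at most $2\ell$. Choose these paths in a Borel way, and let $\Theta$ be the set of their edges. By fact (a),
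\[|\Theta|_w\leq 2\ell a\leq (2\ell_*+4)a^{1/2}.\]
\end{proof}

Since $\delta$ was arbitrary, Proposition \ref{prop-merge} is proved in both cases. This completes the proofs of the results stated in Section \ref{sec-intro}.

\begin{thebibliography}{BLPS}

\bibitem[A]{aus}T. Austin, Behaviour of entropy under bounded and integrable orbit equivalence, \textit{Geom. Funct. Anal.} \textbf{26} (2016), 1483--1525.

\bibitem[BLPS]{blps}I. Benjamini, R. Lyons, Y. Peres, and O. Schramm, Group-invariant percolation on graphs, \textit{Geom. Funct. Anal.} \textbf{9} (1999), 29--66.

\bibitem[Bo1]{bow}L. Bowen, Measure conjugacy invariants for actions of countable sofic groups, \textit{J. Amer. Math. Soc.} \textbf{23} (2010), 217--245.

\bibitem[Bo2]{bow-oe}L. Bowen, Orbit equivalence, coinduced actions and free products, \textit{Groups Geom. Dyn.} \textbf{5} (2011), 1--15.

\bibitem[BTD]{btd}L. Bowen and R. Tucker-Drob, Superrigidity, measure equivalence, and weak Pinsker entropy, \textit{Groups Geom. Dyn.} \textbf{16} (2022), 247--286.

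\bibitem[BK]{bk}R. M. Burton and M. Keane, Density and uniqueness in percolation, \textit{Comm. Math. Phys.} \textbf{121} (1989), 501--505.

\bibitem[G]{gab}D. Gaboriau, Co\^ut des relations d'\'equivalence et des groupes, \textit{Invent. Math.} \textbf{139} (2000), 41--98.

\bibitem[KM]{km}A. S. Kechris and B. D. Miller, \textit{Topics in orbit equivalence}, Lecture Notes in Math., 1852, Springer-Verlag, Berlin, 2004.

\bibitem[KST]{kst}A. S. Kechris, S. Solecki, and S. Todorcevic, Borel chromatic numbers, \textit{Adv. Math.} \textbf{141} (1999), 1--44.

\bibitem[KL]{kl}D. Kerr and H. Li, Entropy, Shannon orbit equivalence, and sparse connectivity, \textit{Math. Ann.} \textbf{380} (2021), 1497--1562.

\bibitem[KTD]{ktd}Y. Kida and R. Tucker-Drob, Groups with infinite FC-center have the Schmidt property, arXiv:1901.08735.

\bibitem[OW]{ow}D. S. Ornstein and B. Weiss, Ergodic theory of amenable group actions. I. The Rohlin lemma, \textit{Bull. Amer. Math. Soc. (N.S.)} \textbf{2} (1980), 161--164.

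\bibitem[P1]{popa-coh}S. Popa, Some computations of 1-cohomology groups and construction of non-orbit-equivalent actions, \textit{J. Inst. Math. Jussieu} \textbf{5} (2006), 309--332.

\bibitem[P2]{popa-t}S. Popa, Cocycle and orbit equivalence superrigidity for malleable actions of $w$-rigid groups, \textit{Invent. Math.} \textbf{170} (2007), 243--295.

\bibitem[P3]{popa-gap}S. Popa, On the superrigidity of malleable actions with spectral gap, \textit{J. Amer. Math. Soc.} \textbf{21} (2008), 981--1000.

\bibitem[PV]{pv}S. Popa and S. Vaes, Unique Cartan decomposition for $\mathrm{II}_1$ factors arising from arbitrary actions of hyperbolic groups, \textit{J. Reine Angew. Math.} \textbf{694} (2014), 215--239.

\bibitem[RW]{rw}D. J. Rudolph and B. Weiss, Entropy and mixing for amenable group actions, \textit{Ann. of Math. (2)} \textbf{151} (2000), 1119--1150.

\bibitem[Se]{sew}B. Seward, Krieger's finite generator theorem for actions of countable groups I, \textit{Invent. Math.} \textbf{215} (2019), 265--310.

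\bibitem[Si]{singer}I. M. Singer, Automorphisms of finite factors, \textit{Amer. J. Math.} \textbf{77} (1955), 117--133.

\bibitem[TD]{td}R. Tucker-Drob, Invariant means and the structure of inner amenable groups, \textit{Duke Math. J.} \textbf{169} (2020), 2571--2628.

\end{thebibliography}

\end{document}
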